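# A classification of toric gravitational instantons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for a configuration of rod vectors to carry a smooth toric ALE, ALF or AF gravitational instanton, with any number of fixed points. Outside the Gibbons–Hawking family the metric is unique up to scale. We deduce that the number of AF instantons with a given nonzero twist grows exponentially with the Euler characteristic, and we determine their possible Betti numbers. Every lens space of order at least three bounds infinitely many ALF instantons. Each group at infinity admits at most finitely many non-hyperkähler toric ALE instantons.

## 1. Introduction

A *toric instanton* is a complete, noncompact, simply connected Ricci-flat four-manifold with $L^2$ curvature and an effective isometric $T^2$-action with $n$ fixed points, $1\le n<\infty$. We count instantons up to scale and equivariant isometry.

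### Background

We use two known facts. They rest on work of Weinstein, Kunduri–Lucietti [KL] and Li–Sun [LS1, LS2], and are proved in this generality in [ADN1, Theorem 1, Lemma 3.1, Propositions 3.7–3.8].

**(F1)** A toric instanton has global Weyl coordinates:
$$g=V^{-1}|dt-\tau\,d\varphi|^2+Ve^{2\gamma}(d\rho^2+dz^2),\qquad \tau=Y+i\rho V.\tag{1}$$
Here $\tau$ is an axisymmetric harmonic map into the hyperbolic plane, and it determines $\gamma$ up to a constant. Put $z+i\rho=re^{i\theta}$. For a suitable basis $\partial_t,\partial_\varphi$, the distance from $\tau$ to
$$\tau_\infty=i\varepsilon\rho+\tfrac k2(1+\cos\theta)+\tfrac{i|k|}2\sin\theta$$
tends to zero at infinity. The end is ALE ($\varepsilon=0$, $k\neq0$), ALF ($\varepsilon=1$, $k\ne0$) or AF ($\varepsilon=1$, $k=0$).

The fixed points $z_1<\dots<z_n$ cut the axis into rods numbered $0,\dots,n$. A primitive lattice vector $v_a$ vanishes on rod $a$, and consecutive $v_a$ form lattice bases. The map $\tau$ is *tame*: near each point of the axis it stays at bounded distance from the map of a flat metric with the same rod directions.

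**(F2)** Two tame harmonic maps with the same points $z_j$, rod directions and model $\tau_\infty$ coincide.

Write $v_a=x_a\partial_\varphi+y_a\partial_t$. After scaling and choosing signs, $x_{a-1}y_a-x_ay_{a-1}=1$ and
$$v_0=\partial_\varphi,\quad v_1=\beta\partial_\varphi+\partial_t,\quad v_{a-1}+v_{a+1}=e_av_a,\quad v_n=\pm(\partial_\varphi+k\partial_t).\tag{2}$$
We call the integer word $e=(e_1,\dots,e_{n-1})$ the *chain*, and $(\beta;e)$ the *datum*.

An ALF or AF instanton determines its datum up to an overall sign and the reversal $(\beta;e)\mapsto(x_{n-1}/x_n;e_{n-1},\dots,e_1)$. For an AF end, $\pm\beta\bmod 1$ is the *twist*. For an ALE end either Hopf field can serve as $\partial_t$. We take the one with $k>0$, so that $e$ determines $\beta$.

The instantons with chain $\pm(2,\dots,2)$, including those with $n=1$, are the Gibbons–Hawking metrics [LS1, LS2].

### Previous results

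- Biquard and Gauduchon [BG1] classified the Hermitian non-Kähler ALF and AF instantons. They have $n\le3$.
- Li and Sun [LS1] constructed a family of AF instantons for each $n\geq2$ and conjectured uniqueness at fixed twist. In [LS2] they proved $|e_a|\le1$ and a signature bound in the non-hyperkähler case.
- Andersson–Dahl–Nilsson [ADN1] and Dunajski–Mason–Tod [DMT] showed that all toric instantons lie in explicit families of conical metrics. This leaves the question of which members are smooth.
- Explicit examples with $n=4$ appear in [T, J, ADN1], and that case is classified in [ADN2]. There is numerical evidence for two ALF examples with $n=5$ [DMT].
- For AF ends, Aksteiner [Ak] obtained restrictions on the rod data, a convex potential whose critical points are the smooth metrics, an existence criterion under comparison hypotheses, and a catalogue through $n=12$. His convexity principle underlies the uniqueness proof in [ADN2].
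- Toric ALE instantons whose group at infinity lies in $SU(2)$ are hyperkähler [ADN3].

### Results

For a word $w$ of length $m\ge1$, let $Q(w)$ be the tridiagonal matrix with diagonal $w$ and off-diagonal entries $1$. Put $N(w)=|\det Q(w)|$. Up to orientation, $Q(e)$ is the intersection form. Subwords are always nonempty and consecutive, and (2) gives
$$N(e_{a+1},\dots,e_{b-1})=|\det(v_a,v_b)|.$$

A *majorant* of an invertible symmetric matrix $Q$ is a positive definite matrix $P$ with $PQ^{-1}P=Q$. Define
$$\sigma(w)=\min_{P\text{ majorant of }Q(w)}\ \max_{1\le j\le m}\ \frac{\det P_{<j}+\det P_{>j}}{N(w)}.$$
Here $P_{<j}$ and $P_{>j}$ are the principal submatrices on the indicated indices, and empty determinants equal $1$. Set $\sigma(w)=\infty$ if $N(w)=0$. For example, $\sigma(w)=2/|w|$ for a single letter. Since $\sigma(w)$ is defined by a finite semialgebraic problem, its comparison with $1$ is decidable.

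**Theorem A.** *Let $n\ge2$ and $e\in\mathbb Z^{n-1}$, with $e\ne\pm(2,\dots,2)$.*

*(a) There is an ALF or AF toric instanton with datum $(\beta;e)$ if and only if*
$$|x_n|=1,\qquad |x_a|<1\quad(0<a<n),\qquad \sigma(w)>1\ \text{ for every subword } w \text{ of } e.$$

*(b) There is an ALE toric instanton with chain $e$ if and only if $\sigma(e)=1$ and $\sigma(w)>1$ for every proper subword $w$.*

*In both cases the instanton is unique.*

**Theorem B.**

1. *For $\beta\notin\mathbb Z$ and $n\ge4$, the number of AF toric instantons with twist $\beta$ and $n$ fixed points lies between $(2^{n-3}-1)/12$ and $3^n$.*
2. *A pair $(b_+,b_-)$ occurs for an AF toric instanton if and only if either $b_++b_-=1$, or $b_+\le2b_-$ and $b_-\le2b_+$.*
3. *Every toric ALF model with $\beta\notin\mathbb Z$ is the asymptotic model of toric instantons with arbitrarily large $n$. These models include every lens space of order at least $3$. For $\beta\in\mathbb Z$, only the Gibbons–Hawking and Taub-bolt metrics occur.*
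4. *A non-hyperkähler toric ALE instanton with group $\Gamma$ has $n\le1+5\exp(13|\Gamma|^2)$. There are at most finitely many for each $\Gamma$.*
5. *The non-hyperkähler toric instantons with $n=5$ are the AF family $(\beta;1,0,0,1)$, $0<\beta<1$, and exactly two ALF instantons, $(\frac23;1,0,1,-1)$ and $(\frac23;1,-1,-1,1)$.*

What is new is the unconditional necessary and sufficient criterion, for all three types of end, and its consequences in Theorem B. The uniqueness statement covers Li and Sun's rod structures for every $n$. We claim no priority for the conical metrics themselves, or for the principle that convexity yields uniqueness. Theorem A(b) reduces the toric Bando–Kasue–Nakajima conjecture to an arithmetic question about $\sigma$, which we do not settle.

The starting point is the method of Biquard and Gauduchon [BG2]. They encode conical metrics by a convex function $A+\sum a_j|z-z_j|$, treat the cone angles as unknowns, and impose the lattice relations. We replace the weights $a_j$ by an orthogonal involution $R$. Their case is $R_{ij}=2\sqrt{a_ia_j}-\delta_{ij}$, whose leading minors are, up to sign, the slopes of the convex function. In general the cone angles become the leading minors of a majorant, and the rod lengths become the Lagrange multipliers of a convex minimization problem.

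## 2. The conical metrics

Fix $\varepsilon\in\{0,1\}$. Let $Z=\operatorname{diag}(z_1,\dots,z_n)$, let $R$ be real symmetric with $R^2=1$, and let $0\ne s\in\mathbb R^n$. Put $\Pi_\pm=(1\pm R)/2$. Call $(Z,R,s)$ *balanced* if there are $s_\pm\in\operatorname{im}\Pi_\pm$ with
$$s=s_++\varepsilon s_-,\qquad \Pi_-Z\Pi_+=-\tfrac12s_-s_+^T.\tag{3}$$
For $\varepsilon=1$ this says that $R$ commutes with $Z+\frac12ss^T$.

Write $z-z_j+i\rho=r_je^{i\theta_j}$ and $T=\operatorname{diag}(\tan\frac{\theta_j}2)$. Define
$$\tau=i\varepsilon\rho+s^T(R-iT)^{-1}s,\qquad e^{2\gamma}=\frac{|\det(R-iT)|^2}{\det(1+T^2)}.\tag{4}$$
A subscript $[a]$ denotes truncation to the first $a$ indices. Put $u_0=\partial_\varphi$ and
$$u_a=\det R_{[a]}\;\partial_\varphi+s_{[a]}^T\operatorname{adj}(R_{[a]})s_{[a]}\;\partial_t .$$

**Proposition 1.** *Let $(Z,R,s)$ be balanced, with $z_1<\dots<z_n$ and each pair $u_{j-1},u_j$ independent. Then the metric given by (1) and (4):*

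*(i) is Ricci-flat;*

*(ii) extends smoothly over $z_j$ and the two adjacent open rods, for the torus with lattice $\mathbb Zu_{j-1}+\mathbb Zu_j$, so that in particular $\tau$ is tame;*

*(iii) is asymptotic, with all derivatives, to the model with $k=s^TRs$.*

*Proof.* Put $D=\operatorname{diag}(r_j)$, so that $\rho T^{\pm1}=D\mp(z-Z)$. Let $L=\rho(RT^{-1}R+T)>0$. Since $(R-iT)T^{-1}(R+iT)=L/\rho$,
$$(R-iT)^{-1}=W_1+iW_2,\qquad W_2=\rho L^{-1},\quad W_1=T^{-1}RW_2.\tag{5}$$
Thus $V>0$. Write $\psi=(R-iT)^{-1}s$.

**(i)** Put $h=1/V$, $*d\rho=dz$ and $\partial=\partial_\rho-i\partial_z$. In Ernst's form, Ricci-flatness asks for a function $\chi$ such that
$$dY=-\frac{\rho}{h^{2}}*d\chi,\qquad d\Big(\frac{\rho}{h^{2}}*(h\,dh-\chi\,d\chi)\Big)=0,\qquad 2\partial\gamma=\frac{\rho\,((\partial h)^2-(\partial\chi)^2)}{2h^2}.\tag{6}$$

First let $\varepsilon=1$. By (3),
$$K:=L+ss^T=\sum_\pm\big(2\Pi_\pm D\Pi_\pm+s_\pm s_\pm^T\big),$$
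which commutes with $R$. Put $\kappa=K^{-1}s$, $\kappa_\pm=\Pi_\pm\kappa$ and $\eta_\pm=s^T\kappa_\pm$. Then
$$h=1-\eta_+-\eta_-,\qquad L^{-1}=K^{-1}+\frac{\kappa\kappa^T}h,\qquad \psi=\frac\rho h(T^{-1}R+i)\kappa,$$
and $d\eta_\pm=-2\kappa_\pm^T\,dD\,\kappa_\pm$.

*First equation.* Take $\chi=\eta_+-\eta_-$, so that $d\chi=-2\kappa^TdD\,R\kappa$. We have
$$dY=\operatorname{Re}(i\psi^TdT\,\psi)=-2\rho^2h^{-2}\kappa^T(d\log T)R\kappa .$$
The equation follows from $\rho\,d\log T=-*dD$.

*Second equation.* Let $\xi_\pm=\eta_\pm/(1-\eta_\pm)=\frac12s_\pm^T(\Pi_\pm D\Pi_\pm)^{-1}s_\pm$, with the inverse taken on $\operatorname{im}\Pi_\pm$. Then
$$\frac{d\chi}{h^2}=\frac{(1+\xi_-)^2d\xi_+-(1+\xi_+)^2d\xi_-}{(1-\xi_+\xi_-)^2}.$$
The substitution $s_\pm\mapsto\lambda^{\pm1/2}s_\pm$ preserves (3) and sends $\xi_\pm$ to $\lambda^{\pm1}\xi_\pm$. It turns the displayed form into $\lambda j_1+j_0+\lambda^{-1}j_{-1}$. The first equation holds for every $\lambda>0$, so $\rho*j_1$ and $\rho*j_{-1}$ are closed. Finally,
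$$j_{-1}-j_1=-\frac{(1-\xi_-^2)d\xi_++(1-\xi_+^2)d\xi_-}{(1-\xi_+\xi_-)^2}=\frac{h\,dh-\chi\,d\chi}{h^2}.$$

*Third equation.* We have $RW_1+TW_2=1$ and, by symmetry, $W_1=W_2RT^{-1}$. Hence $RW_2R+TW_2T=T$. The formula for $L^{-1}$ turns the diagonal of this identity into
$$(1+T_{jj}^2)(W_2)_{jj}=T_{jj}+\frac{4\rho}h(\kappa_+)_j(\kappa_-)_j .$$
Differentiating (4) therefore gives $2\,d\gamma=\frac{4\rho}h\sum_j(\kappa_+)_j(\kappa_-)_j\,d\theta_j$.

Put $F=(z-i\rho-Z)^{-1}$. Then $\partial\theta_j=F_{jj}$ and $\partial D=-iDF$. With $m_0=\kappa_+^TF\kappa_-$ and $m_\pm=\kappa_\pm^TDF\kappa_\pm$, the third equation becomes
$$hm_0+2m_+m_-=0.\tag{7}$$

Choose $(a,b)\in\mathbb C^2\setminus0$ so that $w=F(a\kappa_++bD\kappa_-)$ satisfies $s^Tw=b(1-\eta_-)$. Since $2\Pi_\pm D\kappa_\pm=(1-\eta_\pm)s_\pm$, we get
$$\Pi_-(z-i\rho-Z-\tfrac12ss^T)w=0.$$
The matrix in parentheses is invertible and commutes with $R$, so $\Pi_-w=0$. Pair $w$ with $\kappa_-$ and with $D\kappa_+$, using $\kappa_+^TD^2F\kappa_-=-\kappa_+^TZ\kappa_-=\frac12\eta_+\eta_-$. This gives
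$$am_0+bm_-=0,\qquad am_+-\tfrac h2b=0.$$
The determinant of this system vanishes, which is (7).

For $\varepsilon=0$, apply the case $\varepsilon=1$ to $\lambda^{1/2}s_++\lambda^{-1/2}s_-$. Divide $g$, $\tau$ and $t$ by $\lambda$, and let $\lambda\to\infty$.

**(ii)** Let $C,S$ be diagonal with entries $C_m=\cos\frac{\theta_m}2$ and $S_m=\sin\frac{\theta_m}2$. Put $\Omega=Ve^{2\gamma}$. Then $g=\Omega(d\rho^2+dz^2)+\Omega^{-1}|\Theta|^2$, where
$$\Theta=\det(CR-iS)\,(dt-\tau\,d\varphi)=\det\begin{pmatrix}CR-iS&Cs\\ s^Td\varphi&dt-i\varepsilon\rho\,d\varphi\end{pmatrix}.$$
This expression has real coefficients, is affine in $i\rho$, and is linear in each pair $(C_m,-iS_m)$. On rod $a$ it equals $\lambda_a:=\iota_{u_a}(d\varphi\wedge dt)\ne0$, up to a phase.

We have $\rho T^{\pm1}\le2D$ and $V-\varepsilon=s^TL^{-1}s=\bar\psi^TT\psi/\rho$. Hence $V\ge c(1+|\tau|^2)$ on bounded sets, with $c>0$. It follows that $\Omega$ is locally bounded below along each open rod.

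Write $z-z_j+i\rho=\frac12(p+iq)^2$, so that $\sqrt{2r_j}\,(C_j,-iS_j)=(p,-iq)$. Near $z_j$ and its two open rods, the pairs with $m<j$ have the form $(1+\rho^2\ast,\ i\rho\,\ast)$. Those with $m>j$ have the form $-i(i\rho\,\ast,\ 1+\rho^2\ast)$. Each $\ast$ denotes a real analytic function of $(p^2,q^2)$.

Let $\delta=|\det(u_{j-1},u_j)|$, $d\phi_1=\lambda_j/\delta$ and $d\phi_2=\lambda_{j-1}/\delta$. Up to signs, these forms are dual to $u_{j-1},u_j$. Multilinearity gives, up to a phase,
$$\sqrt{2r_j}\,\Theta=\delta(p\,\vartheta_1-iq\,\vartheta_2),\qquad \vartheta_1=d\phi_1+q^2\vartheta_1',\quad \vartheta_2=d\phi_2+p^2\vartheta_2',$$
where the real covectors $\vartheta'_1,\vartheta'_2$ are analytic in $(p^2,q^2)$.

Write $\vartheta_1\wedge\vartheta_2=\omega\,d\phi_1\wedge d\phi_2$. The Gram determinant of $\partial_t,\partial_\varphi$ is $\rho^2$, so $2r_j\Omega=\delta|\omega|$. Thus $\omega$ never vanishes, and it equals $1$ at the origin. We obtain
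$$g/\delta=\omega(dp^2+dq^2)+\omega^{-1}(p^2\vartheta_1^2+q^2\vartheta_2^2).$$
This differs from $\omega\,(dp^2+p^2d\phi_1^2+dq^2+q^2d\phi_2^2)$ by a quadratic form in $p^2d\phi_1$ and $q^2d\phi_2$ with coefficients analytic in $(p^2,q^2)$. It is therefore smooth in the coordinates $(pe^{i\phi_1},qe^{i\phi_2})$.

**(iii)** Let $O(1/r)$ denote analytic functions of $(1/r,\cos\theta)$ that vanish at $1/r=0$. Then $T=\tan\frac\theta2\,(1+O(1/r))$. Substitute this in (4) and (5), and use the exact values at $\theta=0,\pi$:
$$V=\varepsilon+\frac{|s|^2}{2r}(1+O(1/r)),\qquad Y=\frac k2(1+\cos\theta)+\sin^2\theta\;O(1/r),$$
and $e^{2\gamma}=1+\sin^2\theta\;O(1/r)$. When $\varepsilon=0$ we have $|s|^2=k$. These expansions give the asymptotics of both $g$ and $\tau$. ∎

## 3. Cone angles as minors of a majorant

Fix $\varepsilon$ and a datum with $|x_n|=1$. If $\varepsilon=0$, assume that $k=y_n/x_n>0$. Let $f_1,\dots,f_n$ be the standard basis of $\mathbb R^n$, and put
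$$J=Q(\beta,e_1,\dots,e_{n-1}).$$
By (2), $x_a=\det J_{[a]}$ and $y_a=f_1^T\operatorname{adj}(J_{[a]})f_1$.

Write a majorant of $J$ as $H=BB^T$, with $B$ lower triangular and with positive diagonal. Set
$$R=B^{-1}JB^{-T},\qquad s=B^{-1}f_1,\qquad \mu(H)=|s|^2=f_1^TH^{-1}f_1,\qquad \alpha_a(H)=\det H_{[a]}.$$
Then $R^2=1$, $s^TRs=k$ and $\alpha_0=\alpha_n=1$. Since $B$ is triangular,
$$v_a=\alpha_au_a.\tag{8}$$
Thus $2\pi\alpha_a$ will be the cone angle along rod $a$.

The majorants form the symmetric space $\mathcal X_1$ of $O(J)$, in which any two points are joined by a unique geodesic. The geodesics through $H$ are $B\exp(\lambda A)B^T$, with $A$ symmetric and $AR=-RA$.

For $k>0$, let $\mathcal X_0=\{\mu=k\}=\{Rs=s\}$. This is a closed totally geodesic copy of the space of majorants of $Q(e)$. Its tangent vectors are those $A$ with $As=0$.

We work on $\mathcal X=\mathcal X_\varepsilon$. For $l\in\mathbb R^{n-1}$, choose $Z$ with $z_{a+1}-z_a=l_a$, and define
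$$\mathcal E_l=\tfrac12\mu+\sum_{a=1}^{n-1}l_a\log\alpha_a .$$
Inequalities on $l$ are meant entrywise.

**Lemma 2.**

*(a) No nonzero $R$-invariant coordinate subspace is orthogonal to $s$.*

*(b) The functions $\mu$ and $\log\alpha_a$ are geodesically convex. The sets $\{\mu\le c,\ \text{all }\alpha_a\le c\}$ are compact.*

*(c) A point $H\in\mathcal X$ is critical for $\mathcal E_l$ if and only if $(Z,R,s)$ is balanced.*

*(d) For $l>0$, the function $\mathcal E_l$ has exactly one critical point $H_l$, and it is the unique minimum.*

*Proof.* (a) Suppose such a subspace contains $f_j$. The block decomposition of $R$ shows that $u_{j-1}$ and $u_j$ are multiples of one vector, computed from the complementary block. This contradicts (8).

(b) Along a geodesic, at $\lambda=0$,
$$\mu''=|As|^2,\qquad(\log\alpha_a)''=\sum_{i\le a<j}A_{ij}^2.\tag{9}$$
This proves convexity. Since $\|R_{[a]}\|\le1$, equation (8) gives
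$$\alpha_a\ge c_0/(1+\mu)\quad\text{for some }c_0>0.\tag{10}$$
So on the sets in question, $B_{aa}^2=\alpha_a/\alpha_{a-1}$ is bounded above and below.

The first column of $B^{-1}$ is $s$, which is bounded. If the first $a$ columns are bounded, then so is $B_{[a]}$, and hence so is $B^{-1}Jf_a=RB^Tf_a$. As $J$ is tridiagonal with off-diagonal entries $1$, column $a+1$ is bounded too. Thus $B^{-1}$ and $B$ are bounded.

(c) We have $\operatorname{tr}A=0$, so the first derivative of $\mathcal E_l$ is $-\operatorname{tr}((Z+\frac12ss^T)A)$. Its vanishing for all tangent vectors $A$ is equivalent to (3).

(d) By (10) and (b), the sublevel sets of $\mathcal E_l$ are compact. If its second derivative vanishes in the direction $A$, then (9) shows that $A$ is diagonal and $As=0$. The image of $A$ is then an $R$-invariant coordinate subspace orthogonal to $s$, so $A=0$. Hence $\mathcal E_l$ is strictly convex. ∎

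**Proposition 3.** *An instanton with the given $\varepsilon$, datum and rod lengths $l>0$ exists if and only if $\alpha_a(H_l)=1$ for all $a$. It is then given by (4).*

*Proof.* By Lemma 2, Proposition 1 and (8), the point $H_l$ defines a Ricci-flat metric with the prescribed rods and model, and with cone angles $2\pi\alpha_a(H_l)$. If all $\alpha_a=1$, it is a smooth instanton.

Conversely, an instanton with these data has the same $\tau$, by (F2). Both metrics are smooth along rod $0$, so they have the same $\gamma$. Smoothness along the other rods forces $\alpha_a=1$. ∎

## 4. Splitting along a subword

Fix a subword $w=(e_{a+1},\dots,e_{b-1})$. Put
$$E=\operatorname{span}(f_{a+2},\dots,f_b),\qquad I=\{a+1,\dots,b\},$$
so that $J|_E=Q(w)$. Let $\mathbb R^{[c]}$ be the span of the first $c$ basis vectors, and $\mathbb R^I$ the span of those indexed by $I$. By tridiagonality,
$$\tilde E:=B^TE=\{\xi\in\mathbb R^{[b]}:\ \xi\perp s,\ R\xi\perp\mathbb R^{[a]}\}.\tag{11}$$

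Say that $H$ *splits along $w$* if $\tilde E$ is $R$-invariant. Equivalently, $Q(w)$ is invertible and $H$ is the direct sum of a majorant $P$ on $E$ and a majorant on the $J$-orthogonal complement $E^\perp$. In that case $\tilde E$ is a hyperplane in $\mathbb R^I$.

**Lemma 4.** *If $H$ splits along $w$, then*
$$\alpha_{a+j}=\frac{\alpha_b\det P_{<j}+\alpha_a\det P_{>j}}{N(w)}\qquad(0<j<b-a).\tag{12}$$
*Replacing $P$ by another majorant of $Q(w)$ changes neither $\mu$ nor any $\alpha_c$ with $c\notin(a,b)$.*

*Proof.* The covector $f_1^T$ vanishes on $E$. For $c\le a$ we have $\mathbb R^{[c]}\subset E^\perp$, and for $c\ge b$ we have $\mathbb R^{[c]}\supset E$. Also $\det P=N(w)$. These facts give the last assertion.

Put $\xi_j=f_{a+1+j}$ for $j\geq1$, and write $Q=Q(w)$. Then $f_{a+1}=f'+\xi_0$, with $f'\in E^\perp$ and $\xi_0=Q^{-1}\xi_1\in E$. The two terms of the resulting expansion of $f_1\wedge\dots\wedge f_{a+j}$ are $H$-orthogonal. Hence
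$$\alpha_{a+j}=|f_1\wedge\dots\wedge f_a\wedge f'|_H^2\,\det P_{<j}+\alpha_a\,|\xi_0\wedge\dots\wedge\xi_{j-1}|_P^2 .$$
Taking $j=b-a$ shows that the first coefficient is $\alpha_b/N(w)$.

The vectors $Q\xi_0,\dots,Q\xi_{j-1}$ are unitriangular combinations of $\xi_1,\dots,\xi_j$, and $P=QP^{-1}Q$. So the last squared norm is $\det (P^{-1})_{[j]}$. By Jacobi's identity this equals $\det P_{>j}/\det P$. ∎

Taking $w=e$ gives $\sigma(e)=\min_{\mathcal X_0}\max_{0<c<n}\alpha_c$. In particular, by Lemma 2(b), the minimum defining $\sigma$ is attained for every word with $N\ne0$.

**Lemma 5.** *Let $H$ be critical for $\mathcal E_l$, with $l\ge0$. Suppose that $l_{a+1}=\dots=l_{b-1}=0$ is a maximal run of zeros. Then $H$ splits along $w$.*

*Proof.* By maximality, $\mathbb R^I$ is an eigenspace of $Z$. By (3),
$$[Z,R]=s_+s_-^T-s_-s_+^T.$$
The $I\times I$ block of the left side vanishes, so the restrictions of $s_+$ and $s_-$ to $I$ are dependent. Thus $E'=\{\xi\in\mathbb R^I:\xi\perp s_\pm\}$ has dimension at least $|I|-1$.

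On $E'$ we have $[Z,R]=0$, so $R$ preserves $E'$. By (11), $E'\subset\tilde E$. Comparing dimensions gives $E'=\tilde E$. ∎

**Lemma 6.** *Let $l>0$ and $H=H_l$, and assume $R\ne\pm1$.*

*(a) No proper nonzero coordinate subspace is $R$-invariant.*

*(b) If $H$ splits along $w$ and $Q(w)$ is not negative definite, then $\varepsilon=0$ and $w=e$.*

*Proof.* First, $s_+$ and $s_-$ are both nonzero. Otherwise $R$ commutes with $Z$ and is diagonal, and $s$ is an eigenvector of $R$. By Lemma 2(a), $s$ has no zero entry. This would give $R=\pm1$.

(a) An invariant coordinate subspace would make the rank-one matrix $s_-s_+^T=-2\Pi_-Z\Pi_+$ block diagonal. Then $s_+$ and $s_-$ would lie in the same block. The other block would contradict Lemma 2(a).

(b) The space $E_+=\tilde E\cap\operatorname{im}\Pi_+$ is nonzero and orthogonal to $s_+$. By (3), $ZE_+\subset\mathbb R^I\cap\operatorname{im}\Pi_+$. By Lemma 2(a), $E_+$ contains no coordinate vector, so it is not $Z$-invariant.

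Hence $\mathbb R^I=\tilde E+ZE_+$, and this space is $R$-invariant. By (a), $w=e$. Then $\tilde E=s^\perp$, so $s$ is an eigenvector of $R$. Since $s_\pm\ne0$, this forces $\varepsilon=0$. ∎

## 5. Proof of Theorem A

Call a subword *relevant* if $\varepsilon=1$, or if $\varepsilon=0$ and the subword is proper.

**Necessity.** Suppose an instanton exists, with lengths $l$. Then $H=H_l$ has all $\alpha_c=1$. If $R=\pm1$, then (8) gives $x_c=(\pm1)^c$ and $e=\pm(2,\dots,2)$, which is excluded. So Lemma 6 applies.

We have $|x_c|=|\det R_{[c]}|\le1$. Equality would make $\mathbb R^{[c]}$ invariant under $R$, so $|x_c|<1$ for $0<c<n$. If $\varepsilon=0$, then $H$ minimizes $\sum l_c\log\alpha_c$ on $\mathcal X_0$ with value zero, so $\sigma(e)=1$.

Suppose that $\sigma(w)\le1$ for a relevant subword $w$. The instanton also has chain $-e$, and $\sigma(-w)=\sigma(w)$. So we may assume that $Q(w)$ is not negative definite.

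Consider the reflection equal to $-1$ on $E$ and to $1$ on $E^\perp$. It lies in $O(J)$, and it preserves $\mu$ and each $\alpha_c$ with $c\notin(a,b)$. In particular it acts isometrically on $\mathcal X$.

Let $H'$ be the midpoint of $H$ and its reflected image. It is fixed by the reflection, so it splits along $w$. By convexity,
$$\mu(H')\le\mu(H),\qquad \alpha_c(H')\le1\quad(c\notin(a,b)).$$
Replace $H'|_E$ by a majorant attaining $\sigma(w)$. By Lemma 4, the result $H''\in\mathcal X$ has $\mu(H'')\le\mu(H)$ and all $\alpha_c(H'')\le1$. Thus $\mathcal E_l(H'')\le\mathcal E_l(H)$, and so $H''=H$. Then $H$ splits along $w$, contradicting Lemma 6(b).

**Sufficiency.** We first find $H\in\mathcal X$ and $l\ge0$ such that
$$H\text{ is critical for }\mathcal E_l,\qquad\alpha_c(H)\le1,\qquad l_c\log\alpha_c(H)=0,\tag{13}$$
with $l\ne0$ if $\varepsilon=0$.

For $\varepsilon=0$, we have $N(e)\neq0$, so we can choose $\beta$ with $|x_n|=1$ and $k>0$. Take a minimizer of $\max_{0<c<n}\log\alpha_c$ on $\mathcal X_0$. The minimum is $\log\sigma(e)=0$, and the first-order condition is (13).

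For $\varepsilon=1$, we claim that some majorant has $\alpha_c<1$ for all $0<c<n$. No two consecutive $x_c$ vanish. So the subspaces $\mathbb R^{[c]}$ with $x_c\ne0$ decompose $\mathbb R^n$ into $J$-orthogonal lines and hyperbolic planes. A direct sum of majorants on these pieces has $\alpha_c=|x_c|$ whenever $x_c\neq0$. If $x_c=0$, then $\alpha_c/\alpha_{c-1}$ is the squared length of a null vector in one of the planes, and this can be made arbitrarily small. The claim follows.

By Lemma 2(b), $\mu$ attains its minimum on $\{\text{all }\alpha_c\le1\}$. Apply the Fritz John multiplier rule at a minimizer. If the multiplier of $\mu$ were zero, a nontrivial combination $\sum l_c\log\alpha_c$ with $l\ge0$ would have a critical point of value zero. By convexity this would be its global minimum, contradicting the claim. So we obtain (13).

Now suppose that some $l_c$ vanishes, and take a maximal run of zeros. Its subword $w$ is relevant, and $\alpha_a=\alpha_b=1$. By Lemma 5, $H$ splits along $w$. Then (12) gives $\sigma(w)\le1$, contrary to hypothesis. Hence $l>0$ and all $\alpha_c=1$, and Proposition 3 supplies the instanton.

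**Uniqueness.** Suppose that $l$ and $l'$ both give instantons. Then $H_l$ and $H_{l'}$ both minimize $\mu$ on $\{H\in\mathcal X:\text{all }\alpha_c=1\}$. So they have the same value of $\mathcal E_l$, and they coincide by Lemma 2(d).

This common point is critical for every $l''$ on the line through $l$ and $l'$. If $\varepsilon=0$, it is critical for every $l''$ in their span. Suppose that $l\ne l'$ when $\varepsilon=1$, or that they are not proportional when $\varepsilon=0$. Then some such $l''\ge0$ has a zero entry, and we can take $l''\neq0$ if $\varepsilon=0$. Lemma 5 and (12) give a relevant subword with $\sigma\le1$, which we have excluded.

For $\varepsilon=0$, proportional lengths give homothetic metrics. ∎

## 6. Proof of Theorem B

**Lemma 7.** *Let $w$ be an integer word of length $m$, and put $N=N(w)$.*

*(a) If $\sigma(w)\le1$ and all $|w_j|\le1$, then $N\ge4$.*

*(b) If $\sigma(w)\le1$, then $m\le5\exp(13N^2)$.*

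*(c) If $m\le4$ and all $|w_j|\le1$, then $\sigma(w)>1$, except that $\sigma(\pm(1,-1,1,-1))<1$.*

*Proof.* Write $Q=Q(w)$. In (a) and (b), let $P$ attain $\sigma(w)$.

(a) Put $d_j=\det P_{<j}$. Then $d_1=1$, $d_{m+1}=N$, and $d_j<N$ for $j\le m$. In particular $N\ge2$. Fischer's inequality gives
$$N\le d_{j+1}\det P_{>j}\le d_{j+1}(N-d_j).$$
If $N=2$, then $d_2\ge2$, so $m=1$. If $N=3$, the successive lower bounds for $d_2,d_3,d_4$ are $\frac32,2,3$, so $m\le3$.

Words of length $m\le3$ with $|w_j|\le1$ have $N\le m$. This leaves only $N=m=3$. In that case equality holds throughout, so $P$ is diagonal. But then $(QP^{-1}Q)_{13}\ne0=P_{13}$, a contradiction.

(b) Fischer's inequality also gives $(P^{-1})_{jj}\le\det P_{<j}\det P_{>j}/N\le N/4$. Since $-P^{-1}\le Q^{-1}\le P^{-1}$, the eigenvalues of $Q$ satisfy
$$\sum_i|\lambda_i|^{-1}\le\operatorname{tr}P^{-1}\le mN/4.\tag{14}$$

The integers $\xi_j=(-1)^j\det Q_{<j}$, with $\xi_0=0$, solve $\xi_{j-1}+w_j\xi_j+\xi_{j+1}=0$. No two consecutive ones vanish. Also $|\xi_j|\le\det P_{<j}\le N$, because $-P\le Q\le P$.

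For an integer $L\geq1$, let $\phi$ be a tent function of slope $1$ and height $2L$ supported in $\{1,\dots,m\}$. Then $|\phi\xi|^2\ge L^3$. The vector $Q(\phi\xi)$ is supported on at most $5L$ consecutive indices, and its entries are bounded by $2N$. Therefore
$$|Q(\phi\xi)|\le(5N/L)\,|\phi\xi|.$$

Given $i\le m/5$, take $L=\lfloor m/(5i)\rfloor\ge m/(10i)$ and place $i$ such tents in disjoint windows of length $5L$. By min–max, the $i$-th smallest $|\lambda|$ is at most $50Ni/m$. Hence
$$\sum_i|\lambda_i|^{-1}\ge\frac m{50N}\log\frac m5 .$$
Comparison with (14) proves (b).

(c) For $m\le3$, use (a). For $m=4$,
$$\det Q=w_1w_2w_3w_4-w_1w_2-w_1w_4-w_3w_4+1.$$
So $N\le3$, and (a) applies, unless $w=\pm(1,-1,1,-1)$, where $N=5$.

For this word take $P=(Q^2)^{1/2}$. On each of the ordered index pairs $(1,3)$ and $(4,2)$ it is
$$\frac1{\sqrt{5+2\sqrt5}}\begin{pmatrix}2+\sqrt5&1\\1&3+\sqrt5\end{pmatrix},$$
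and its other entries vanish. Each block has determinant $\sqrt5$, with $P_{11}<1.42$ and $P_{33}<1.75$. The sums $\det P_{<j}+\det P_{>j}$ take the two values $1+\sqrt5P_{33}$ and $P_{11}(1+P_{33})$. Both are less than $5$. ∎

Applied to one-letter subwords, Theorem A recovers the bound $|e_a|\le1$ of [LS2]. Below we specify rod vectors up to sign.

**Part 1.** Take $0<\beta<1$ and put
$$\mathsf A=\beta\partial_\varphi+\partial_t,\qquad \mathsf B=v_0-\mathsf A,\qquad \mathsf C=\mathsf A-\mathsf B.$$
These vectors all have $|x|<1$, and any two of them form a lattice basis.

Let $v_1,\dots,v_{n-1}$ be any word in $\mathsf A,\mathsf B,\mathsf C$ with adjacent letters distinct and with no $\mathsf C$ among the first two or last two letters. Put $v_n=\pm v_0$. Then all $|e_a|\le1$, and every subword of $e$ has $N\le2$. By Lemma 7(a) and Theorem A, each such word gives an AF instanton.

The words starting with $\mathsf{AB}$ correspond to walks of $n-4$ steps on a triangle that start at $\mathsf B$ and do not end at $\mathsf C$. There are $(2^{n-3}+(-1)^n)/3$ of these. Each instanton has at most four data, which gives the lower bound. The upper bound follows from uniqueness, $|e_a|\le1$ and $|x_1|<1$.

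**Part 2.** For an AF instanton, $Q(e)$ is degenerate. So $J$ has signature $(b_++1,b_-+1)$ for one orientation, and $n=b_++b_-+2$.

As $y_n=0$, the conditions of Theorem A are open in $\beta$. We may therefore take $\beta$ irrational, so that no $x_a$ vanishes. The sequence $x_0,\dots,x_n$ then consists of $b_-+2$ maximal runs of constant sign.

Three consecutive terms of a run satisfy $|x_{a-1}|+|x_{a+1}|\le|x_a|$, because $e_a\le1$. Hence each run has length at most $3$, and the first and last have length at most $2$. Thus $n+1\le3b_-+4$, that is, $b_+\le2b_-+1$.

Suppose equality holds and $b_-\ge1$. The first two runs are then $x_0,x_1$ and $x_2,x_3,x_4$. The bounds $|x_2|,|x_3|<1$ force $e_1=1$ and $e_2\le0$. So
$$1-\beta=|x_2|<|x_3|\le\beta,$$
and $\frac12<\beta<1$. By reversal, $\beta'=x_{n-1}/x_n$ also lies in $(\frac12,1)$. But $y_{n-1}=-x_n$ and $x_{n-1}\equiv\beta y_{n-1}\pmod 1$, so $\beta+\beta'\in\mathbb Z$. This is a contradiction.

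Therefore $b_+\le2b_-$ or $(b_+,b_-)=(1,0)$. Changing the sign of the datum gives the symmetric statement.

For existence, Kerr and Chen–Teo realize the pairs with $b_++b_-\le1$. For the others, use the words of Part 1 with $\beta$ irrational. Since
$$\frac{y_a}{x_a}-\frac{y_{a-1}}{x_{a-1}}=\frac1{x_{a-1}x_a},$$
the signature of $J$ counts the ascents and descents of $y_a/x_a$.

The words $\mathsf{ABA}$, $\mathsf{ABAB}$ and $\mathsf{BABA}$ give $(b_+,b_-)=(1,1)$, $(2,1)$ and $(1,2)$. The substitution $\mathsf{AB}\to\mathsf{ABAB}$ adds $(1,1)$. The substitutions $\mathsf{AB}\to\mathsf{ABCAB}$ and $\mathsf{BA}\to\mathsf{BACBA}$ add $(2,1)$ and $(1,2)$ in some order. These three vectors generate all lattice points of the cone $b_+\le2b_-$, $b_-\le2b_+$.

**Part 3.** An ALF model fixes the lattice, the primitive vectors $v_0,v_n$, and the linear form $x$. The form $x$ maps the lattice onto $\frac1\nu\mathbb Z$, where $\nu$ is the denominator of $\beta$.

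Suppose $\nu=1$. Outside the Gibbons–Hawking case all interior $x_a$ vanish. Hence $n=2$ and the datum is $(0;\pm1)$, which is Taub-bolt.

Now let $\nu\ge2$. An *edge* is a lattice basis, up to signs, whose two vectors have $|x|<1$. A *triangle* is a triple of lattice vectors any two of which form a basis.

The vector $v_0$ is the sum of the two vectors of an edge, both with $0<x<1$. The subtractive Euclidean algorithm on their $x$-values leads through edges to an edge $\{\mathsf U,\mathsf O\}$ with $x(\mathsf U)=1/\nu$ and $x(\mathsf O)=0$. The same construction from $\pm v_n$ ends at an edge $\{\mathsf U+j\mathsf O,\mathsf O\}$. Connect these two edges by adding $\pm\mathsf O$ repeatedly.

We obtain a finite sequence of edges in which consecutive edges lie in a common triangle. The first edge forms a triangle with $v_0$, and the last forms one with $v_n$.

Construct $v_1,\dots,v_{n-1}$ by alternating between the two vectors of each edge for at least $L$ steps, passing to the next edge through the common vector. Then all $|e_a|\le1$, and $|x_a|<1$ for $0<a<n$. The determinants $|\det(v_a,v_b)|$ are bounded independently of $L$.

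By Lemma 7(b), a subword with $\sigma\le1$ has length bounded independently of $L$. For large $L$, its vectors $v_a,\dots,v_b$ therefore lie in one triangle. This gives $N\le1$, contradicting Lemma 7(a). So Theorem A supplies an instanton for every large $L$.

Finally, a lens space is specified by primitive vectors $v_0,v_n$. It carries two ALF models, given by the forms $x$ with $x(v_0)=1$ and $x(v_n)=\pm1$. Their difference is $2\det(v_0,\cdot)/\det(v_0,v_n)$. If the order is at least $3$, the two forms cannot both be integral.

**Part 4.** Here $N(e)=|\Gamma|$ and $\sigma(e)=1$. Lemma 7(b) bounds $n$. The bound $|e_a|\le1$ and uniqueness then give finiteness.

**Part 5.** By Lemma 7(c), there is no non-hyperkähler ALE instanton with $n=5$. For ALF and AF ends, the subword condition says exactly that all $|e_a|\le1$ and $e\ne\pm(1,-1,1,-1)$.

The bounds $|x_2|,|x_3|<1$ give $e_1,e_4\ne0$, $e_2\ne e_1$ and $e_3\ne e_4$. Normalize $e_1=1$, so that $0<\beta<1$. Seven chains remain:

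| $e$ | $x_5$ | admissible $\beta$ |
|---|---|---|
| $(1,0,0,1)$ | $1$ | all |
| $(1,0,0,-1)$ | $2\beta-1$ | none |
| $(1,0,-1,1)$ | $1+\beta$ | none |
| $(1,0,1,-1)$ | $3\beta-1$ | $2/3$ |
| $(1,-1,0,1)$ | $\beta$ | none |
| $(1,-1,0,-1)$ | $3\beta-2$ | $1/3$ |
| $(1,-1,-1,1)$ | $3\beta-1$ | $2/3$ |

In each admissible case, (2) gives $|x_a|<1$ for $0<a<5$. The fourth and sixth rows are related by reversal and a change of sign, and there are no other identifications between rows. Theorem A now gives the stated list. ∎

## References

- [Ak] S. Aksteiner, *Pure spinor factorization of Belinski–Zakharov solitons and regular gravitational instantons*, arXiv:2611.03750.
- [ADN1] L. Andersson, M. Dahl, G. Nilsson, *On the Geroch conjecture for toric gravitational instantons*, arXiv:2610.41875.
- [ADN2] L. Andersson, M. Dahl, G. Nilsson, *Toric gravitational instantons with four fixed points*, arXiv:2611.05333.
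- [ADN3] L. Andersson, M. Dahl, G. Nilsson, *On the toric Bando–Kasue–Nakajima conjecture*, arXiv:2611.21430.
- [BG1] O. Biquard, P. Gauduchon, *On toric Hermitian ALF gravitational instantons*, Comm. Math. Phys. 399 (2023), 389–422.
- [BG2] O. Biquard, P. Gauduchon, *About a family of ALF instantons with conical singularities*, SIGMA 19 (2023), 079.
- [DMT] M. Dunajski, L. Mason, P. Tod, *The twistor construction of toric gravitational instantons*, arXiv:2610.41867.
- [J] A. Jones, *A new toric ALF gravitational instanton*, arXiv:2611.03221.
- [KL] H. Kunduri, J. Lucietti, *Existence and uniqueness of asymptotically flat toric gravitational instantons*, arXiv:2107.02540; *On the existence of toric ALE and ALF gravitational instantons*, arXiv:2604.15159.
- [LS1] M. Li, S. Sun, *Gravitational instantons and harmonic maps*, arXiv:2507.15284.
- [LS2] M. Li, S. Sun, *Compact toric Einstein four-manifolds*, arXiv:2610.10425, Appendix A.
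- [T] E. Teo, *New asymptotically flat gravitational instanton*, arXiv:2605.28542.
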